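\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Bb}{\overline{B}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Gau}{Gau}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\holim}{holim}

\begin{document}
\title{Flat approximation of diffeological groups and existence of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The smooth singular complex assigns a classifying space $BG$ to every diffeological group $G$, and the classifying space of the underlying abstract group maps to it. We prove that this map is split surjective on homology with finite coefficients, in all degrees, for the diffeomorphism group of every closed manifold and for gauge groups over closed manifolds. This extends Milnor's theorem on finite-dimensional Lie groups. The main step for diffeomorphism groups shows that a plane field on a closed manifold is homotopic to a foliation whenever the rational Pontryagin classes of its normal bundle vanish. In codimension three, it shows that Bott's obstruction is the only obstruction to integrability up to homotopy.
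\end{abstract}
\maketitle

\section{Introduction}

Kihara's model structure on the category $\D$ of diffeological spaces \cite{K1} makes homotopical algebra available for the infinite-dimensional spaces of differential geometry. Such a space has three kinds of families: locally constant, smooth, and continuous. For the usual manifolds of global analysis, the last two give the same homotopy theory \cite{K2}. The comparison of the first two is much less understood. For a group, it asks which bundles can be made flat. For diffeomorphism groups, it is closely tied to the question of which plane fields can be deformed to foliations.

Rational characteristic classes obstruct flatness and integrability, by Chern--Weil theory and Bott's vanishing theorem \cite{Bott}. Finite coefficients behave differently. Milnor \cite{Mi} proved that, for a Lie group with finitely many components, the homology of the abstract group with finite coefficients maps split surjectively onto that of the classifying space. He conjectured that the map is bijective.

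The aim of this paper is to prove Milnor's theorem for diffeomorphism groups and gauge groups, and to apply the method to the existence problem for foliations.

Milnor's proof uses the transfer for the quotient of a compact group by the normalizer of a maximal torus, and these groups have no such quotient. The closest earlier results are due to Nariman. He obtained surjectivity mod $p$ in the stable range for surfaces \cite{N1} and for connected sums of products of spheres \cite{N2}, and surjectivity results in degree three \cite{N3}. The idea of splitting Haefliger's classifying space after completion, by means of the linear action, appears in \cite{N1} for oriented foliations of codimension two. Bott and Heitsch \cite{BH} had earlier used finite linear holonomy to show that Bott's theorem fails over $\Z$. Continuous cohomology with real coefficients is computed in \cite{N4}.

Our approach has two parts. We first split a compact Lie group at the level of spaces, using the decomposition of Jackowski, McClure, and Oliver \cite{JMO}. We then transport the splitting to the infinite-dimensional group by a local-to-global principle.

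\subsection{Classifying spaces of diffeological groups}
Let $\Delta^q$ and $S^{\D}$ be the standard simplices and the singular functor of \cite{K1}. We use the following properties (see \cite[Theorem 1.4, Propositions 2.1 and 5.1, Remark 9.3, and Lemma 9.4]{K1}).
\begin{itemize}
\item[(1)] The category $\D$ is cartesian closed. Affine maps between standard simplices are smooth, and $\Delta^q$ deforms smoothly onto its vertex $(0)$.
\item[(2)] The functor $S^{\D}$ preserves products and homotopies.
\item[(3)] The homotopy groups of $S^{\D}X$ are the smooth homotopy groups $\pi_k^{\D}(X)$.
\end{itemize}

For a diffeological group $G$, let $BG$ be the classifying space of the simplicial group $S^{\D}G$. Let $G^\delta$ be the same group with the discrete diffeology. The identity homomorphism induces a map
\[
\eta: BG^\delta\longrightarrow BG
\]
with homotopy fiber $\Bb G=S^{\D}G/G^\delta$. Diffeomorphism groups and gauge groups are given their functional diffeologies. Over a closed manifold they are Fr\'echet Lie groups \cite[Chapter IX]{KM}, and $BG$ has the homotopy type of the usual classifying space \cite[Section 1.3]{K2}. A bundle classified by a map to $BG$ is {\sl flat} if that map lifts through $\eta$ up to homotopy.

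For a ring $R$, a nonempty space is {\sl $R$-acyclic} if its reduced homology with coefficients in $R$ vanishes. A map is {\sl $R$-acyclic} if all its homotopy fibers are. We omit $R$ when $R=\Z$.

\begin{defn}\label{split}
Let $p$ be a prime. A diffeological group $G$ is {\sl $p$-split} if there is a map $W\longrightarrow BG^\delta$ whose composite with $\eta$ is $\Fp$-acyclic.
\end{defn}

In other words, the universal $G$-bundle becomes flat after a change of base that mod $p$ homology cannot detect. This is not a formal property of diffeological groups (Proposition \ref{counter}).

\subsection{Diffeomorphism groups and gauge groups}

\begin{thm}\label{main}
Let $M$ be a closed manifold. The following diffeological groups, and all their open subgroups, are $p$-split for every prime $p$:
\begin{itemize}
\item[(1)] the diffeomorphism group $\Diff(M)$;
\item[(2)] the gauge group $\Gau(P)$ of a smooth principal $H$-bundle $P$ over $M$, where $H$ is a Lie group with finitely many components.
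\end{itemize}
\end{thm}

\begin{cor}\label{homology}
Let $G$ be a group as in Theorem \ref{main}, and let $k\geq 0$.
\begin{itemize}
\item[(1)] The map $\eta_*:H_k(BG^\delta;A)\longrightarrow H_k(BG;A)$ is split surjective for every local system $A$ of torsion abelian groups on $BG$.
\item[(2)] Every torsion class in $H_k(BG;\Z)$ comes from $H_k(BG^\delta;\Z)$.
\item[(3)] The map $\eta^*:H^k(BG;\Z/m)\longrightarrow H^k(BG^\delta;\Z/m)$ is split injective for all $m\geq 1$. If $H^k(BG;\Z)$ is finitely generated, then $\eta^*$ is injective on $H^k(BG;\Z)$.
\end{itemize}
\end{cor}

For example, the integral cohomology of the mapping class group of a closed oriented surface of genus $g\geq2$ injects into that of the abstract group of orientation-preserving diffeomorphisms, in every degree. Rationally this is false, since the classes $\kappa_i$ with $i\geq 3$ vanish on flat bundles \cite{Mo}.

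\subsection{Existence of foliations and flat structures}
Bott \cite{Bott} proved that polynomials of degree greater than $2n$ in the rational Pontryagin classes vanish on the normal bundle of a foliation of codimension $n$. Thurston \cite{T2} reduced the converse question to a lifting problem. He solved it, for instance, for trivial normal bundles and for fields of two-planes. In general, a plane field of small codimension on a manifold of large dimension meets a long sequence of possible obstructions, with coefficients in homotopy groups that have not been computed. The next theorem avoids computing them.

\begin{thm}\label{foliation}
Let $\tau$ be a plane field of codimension $n\geq2$ on a closed manifold $N$, and let $\xi=TN/\tau$.
\begin{itemize}
\item[(1)] If all the rational Pontryagin classes of $\xi$ vanish, then $\tau$ is homotopic to the tangent field of a smooth foliation.
\item[(2)] If $n=3$, then $\tau$ is homotopic to the tangent field of a smooth foliation if and only if $p_1(\xi)^2=0$ in $H^8(N;\Q)$.
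\end{itemize}
\end{thm}

No orientability is assumed, and the dimension of $N$ is arbitrary. Part 1 applies to every plane field of codimension at least two on a closed manifold with $H^{4i}(N;\Q)=0$ for $i>0$. Examples are lens spaces and all other odd-dimensional rational homology spheres.

A bundle over a $CW$-complex $X$ is {\sl homologically flat} if its pullback along some acyclic map $X'\longrightarrow X$ is flat.

\begin{thm}\label{flat}
Let $M$ be a closed $n$-manifold. Let $E\longrightarrow X$ be a bundle with fiber $M$ and structure group $\Diff(M)$ over a $CW$-complex, and let $T^v$ be its vertical tangent bundle.
\begin{itemize}
\item[(1)] If all the rational Pontryagin classes of $T^v$ vanish, then $E$ is homologically flat.
\item[(2)] If $n=3$, then $E$ is homologically flat if and only if $p_1(T^v)^2=0$ in $H^8(E;\Q)$.
\item[(3)] If $X=S^{k+1}$ with $k\geq1$, and $E$ is given by an element of finite order of $\pi^{\D}_k(\Diff(M))$, then $E$ is homologically flat.
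\end{itemize}
\end{thm}

Two questions are not settled here. We do not prove that $\eta$ is injective on homology with finite coefficients, which would be the full analogue of Milnor's conjecture. Also, for $n\geq 2$ with $n\neq3$, a gap remains between our sufficient condition and Bott's necessary one (see Remark \ref{range}).

Section 2 collects the facts on completions that we need. The splitting property is verified for finite-dimensional Lie groups in Section 3. In Section 4, we use it to approximate Haefliger's classifying space by a fibration with rational fiber. Diffeomorphism groups are treated in Section 5, and gauge groups in Sections 6 and 7. The results stated above are proved in Section 8. The Appendix gives a diffeological group that is not $p$-split for any $p$.

\section{Acyclic maps and completions}
In this section, we recall standard material and give two criteria that are used later. We pass freely between simplicial sets and $CW$-complexes. Maps are replaced functorially by fibrations when necessary.

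\subsection{Acyclic maps}
The class of $R$-acyclic maps is closed under homotopy pullback. By the Serre spectral sequence, it is also closed under composition.

\begin{lem}\label{acyclic}
$(1)$ An $\Fp$-acyclic map induces isomorphisms on homology with coefficients in any local system of $p$-primary torsion groups on its target. It also induces isomorphisms on cohomology with coefficients in $\Z/p^r$.

$(2)$ Let $R=\Z$ or $\Fp$. If $f:X\longrightarrow Y$ induces an isomorphism on $H_*(-;R)$ and $Y$ is simply connected, then $f$ is $R$-acyclic.
\end{lem}
\begin{proof}
(1) An $\Fp$-acyclic space is acyclic for constant coefficients of exponent $p^r$, by induction on $r$. Passing to a colimit gives the same conclusion in homology for all $p$-primary torsion groups. Now apply the Serre spectral sequence.

(2) The homotopy fiber $A$ is connected. If $k>0$ were minimal with $H_k(A;R)\neq0$, the Serre spectral sequence would give $H_{k+1}(Y,X;R)\cong H_k(A;R)\neq 0$.
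\end{proof}

\subsection{Completions}
Let $X^\wedge_p$ denote the Bousfield--Kan $\Fp$-completion of $X$. We use the following results.
\begin{itemize}
\item[(C1)] A fibration $E\longrightarrow B$ has a fiberwise completion $E\longrightarrow\widehat E_p\longrightarrow B$. It is natural in commutative squares, and on each fiber $F$ it is the map $F\longrightarrow F^\wedge_p$ \cite[I.8]{BK}.
\item[(C2)] If $A$ is $\Fp$-acyclic, then $X^\wedge_p\longrightarrow\Map(A,X^\wedge_p)$ is a weak equivalence (\cite[II.2.8]{BK}, \cite[Section 12]{Bou}).
\item[(C3)] If $X$ is connected and $H_1(X;\Fp)=0$, then $X^\wedge_p$ is simply connected and $X\longrightarrow X^\wedge_p$ is a mod $p$ homology isomorphism \cite[VII.3.2]{BK}.
\item[(C4)] If $X$ is $c$-connected with $c\geq1$, then $X^\wedge_p$ is $c$-connected. Its homotopy groups are uniquely divisible by every prime other than $p$ \cite[VI.5.1]{BK}.
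\item[(C5)] Let $F\longrightarrow E\longrightarrow B$ be a fibration sequence of connected spaces in which $\pi_1B$ acts trivially on $H_*(F;\Fp)$. Then $F^\wedge_p\longrightarrow E^\wedge_p\longrightarrow B^\wedge_p$ is a fibration sequence \cite[II.5.1]{BK}.
\end{itemize}
We also recall that a nilpotent space has uniquely $p$-divisible homotopy groups if and only if it is $\Fp$-acyclic \cite[V.3.3]{BK}.

\begin{lem}\label{section}
If an $\Fp$-acyclic map $u:W\longrightarrow B$ lifts through a fibration $E\longrightarrow B$, then $\widehat E_p\longrightarrow B$ has a section.
\end{lem}
\begin{proof}
We may assume that $u$ is a fibration. Lifts of $u$ to $\widehat E_p$ are the sections of the fibration $E''\longrightarrow B$ whose fiber over $b$ is $\Map(W_b,(\widehat E_p)_b)$. By hypothesis, $E''$ has a section. The inclusion of constant maps $\widehat E_p\longrightarrow E''$ is a weak equivalence on fibers by (C2). Hence $\widehat E_p$ has a section as well.
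\end{proof}

\begin{lem}\label{criterion}
Let $G$ be a diffeological group with $H_1(\Bb G;\Fp)=0$. If the fiberwise $p$-completion of $\eta$ has a section, then $G$ is $p$-split.
\end{lem}
\begin{proof}
Let $W$ be the homotopy pullback of the section along the map from $BG^\delta$ to its fiberwise completion. The homotopy fiber of $W\longrightarrow BG$ is that of $\Bb G\longrightarrow(\Bb G)^\wedge_p$. The simplicial set $\Bb G$ has one vertex, so it is connected. Thus the fiber is $\Fp$-acyclic by (C3) and Lemma \ref{acyclic}(2).
\end{proof}

\section{Verification for finite-dimensional Lie groups}
In this section, we prove a space-level form of Milnor's theorem. It is a consequence of \cite{JMO}, and we claim no novelty for it. We give the details because the disconnected group $O(n)$ is needed.

\begin{prop}\label{lie}
A Lie group with finitely many components is $p$-split for every prime $p$.
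\end{prop}

Let $K$ be a compact Lie group with identity component $K_0$. A closed subgroup $P\subset K_0$ is {\sl $p$-toral} if its identity component is a torus and $\pi_0P$ is a $p$-group. It is {\sl $p$-stubborn} if, in addition, $N_{K_0}(P)/P$ is finite and has no nontrivial normal $p$-subgroup. Let $\mathcal C$ be the set of $p$-stubborn subgroups of $K_0$. It is invariant under conjugation by $K$.

Let $\mathcal O$ be the category of the $K$-spaces $K/P$ with $P\in\mathcal C$ and of $K$-maps. Define $\mathcal O_0$ in the same way using $K_0$. Set
\[
X=\hocolim_{\mathcal O}K/P,\qquad X_0=\hocolim_{\mathcal O_0}K_0/P.
\]
The theorem we use is \cite[Theorem 1.4]{JMO}: the map $EK_0\times_{K_0}X_0\longrightarrow BK_0$ is a mod $p$ homology isomorphism.

\begin{lem}\label{stubborn}
The morphism spaces of $\mathcal O$ and $\mathcal O_0$ are finite sets, and $X$ is $\Fp$-acyclic.
\end{lem}
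\begin{proof}
The space of $K$-maps $K/Q\longrightarrow K/P$ is $(K/P)^Q$. It is a finite union of orbits of $N_K(Q)/Q$ \cite[II.5.7]{Br}. This group is finite because $N_{K_0}(Q)/Q$ and $K/K_0$ are finite. The same argument applies to $\mathcal O_0$.

Both $X$ and $X_0$ are therefore $K_0$-$CW$-complexes with isotropy groups in $\mathcal C$. For $Q\in\mathcal C$, the fixed set $X^Q$ is the nerve of the category of objects of $\mathcal O$ under $K/Q$. That category has an initial object, so $X^Q$ is contractible. Likewise, $X_0^Q$ is contractible. We can thus construct $K_0$-maps between $X$ and $X_0$, and $K_0$-homotopies between such maps, cell by cell. Hence $X\simeq X_0$.

Since $BK_0$ is simply connected, the cited theorem and Lemma \ref{acyclic}(2) show that $X_0$ is $\Fp$-acyclic.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lie}]
The inclusion of a maximal compact subgroup is a homotopy equivalence, so it suffices to treat a compact group $K$. Since $\mathcal O$ is a discrete category, the abstract $K^\delta$-sets $(K/P)^\delta$ also form an $\mathcal O$-diagram. Set
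\[
W=\hocolim_{\mathcal O}\ EK^\delta\times_{K^\delta}(K/P)^\delta .
\]
This space maps to $BK^\delta$.

For each object of $\mathcal O$, the natural map
\[
EK^\delta\times_{K^\delta}(K/P)^\delta\longrightarrow EK\times_KK/P
\]
over $BK$ is equivalent to $BP^\delta\longrightarrow BP$. Let $T$ be the identity component of $P$, and let $\mathfrak t$ be its Lie algebra. The homotopy fiber of this map is that of $BT^\delta\longrightarrow BT$, namely $K(\mathfrak t,1)$. It is $\Fp$-acyclic because $\mathfrak t$ is a $\Q$-vector space.

It follows that the homotopy fiber over $BK$ of the source maps to $K/P$ by a mod $p$ homology isomorphism, naturally in $K/P$. Homotopy fibers over a fixed base commute with homotopy colimits. Therefore the homotopy fiber of $W\longrightarrow BK$ has the mod $p$ homology of $X$, and Lemma \ref{stubborn} applies.
\end{proof}

\section{Rational approximation of Haefliger's classifying space}
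In this section, we show that torsion can be removed from the lifting problem for Haefliger structures.

Let $\Gamma_n$ be the \'etale groupoid of germs of smooth diffeomorphisms of $\R^n$, where $n\geq1$. Let
\[
\nu:B\Gamma_n\longrightarrow BO(n)
\]
be the fibration classifying the normal bundle, and let $F$ be its fiber. A vector bundle over a $CW$-complex is the normal bundle of a Haefliger structure if and only if its classifying map lifts through $\nu$ \cite{H}. We need three classical theorems.
\begin{itemize}
\item[(H1)] The space $F$ is $(n+1)$-connected (Haefliger \cite{H}, Mather \cite{Ma}, and Thurston \cite{T1}).
\item[(H2)] The map $\nu^*$ vanishes on $H^j(BO(n);\Q)$ for $j>2n$ (Bott \cite{Bott}).
\item[(H3)] A plane field of codimension $n\geq2$ on a closed manifold is homotopic to the tangent field of a foliation if its normal bundle is that of a Haefliger structure (Thurston \cite{T2}; see also \cite[Section 1.1]{Me}).
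\end{itemize}
Taking germs of linear maps at the origin gives a lift of $\eta:BO(n)^\delta\longrightarrow BO(n)$ through $\nu$.

\subsection{A fibration with rational fiber}

\begin{prop}\label{rational}
There exist a fibration $\nu':E'\longrightarrow BO(n)$ and a map $E'\longrightarrow B\Gamma_n$ over $BO(n)$ such that the fiber $F'$ of $\nu'$ is $n$-connected and its homotopy groups are $\Q$-vector spaces.
\end{prop}
\begin{proof}
We proceed in two steps.

{\sl Step 1: Construction of $\nu'$.}
For each prime $p$, Proposition \ref{lie} gives an $\Fp$-acyclic map to $BO(n)$ that lifts to $BO(n)^\delta$, and hence to $B\Gamma_n$. By Lemma \ref{section}, the fiberwise $p$-completion of $\nu$ has a section.

Let $\widehat E$ be the fiber product over $BO(n)$ of these completions, taken over all primes. The sections define a section $s$ of $\widehat E$. Let $E'$ be the homotopy pullback of
\[
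B\Gamma_n\longrightarrow\widehat E\overset{s}{\longleftarrow}BO(n),
\]
and let $\nu'$ be its projection to $BO(n)$. Since $s$ is a section, the other projection is a map over $BO(n)$ up to a specified homotopy. As $\nu$ is a fibration, we can deform it to a map strictly over $BO(n)$.

{\sl Step 2: The fiber.}
By construction, $F'$ is the homotopy fiber of
\[
c:F\longrightarrow\prod_\ell F^\wedge_\ell ,
\]
where $\ell$ runs over the primes. Both spaces are $(n+1)$-connected by (H1) and (C4). Thus $F'$ is $n$-connected, and in particular simply connected.

Fix $p$. The product of the factors with $\ell\neq p$ is simply connected and has uniquely $p$-divisible homotopy groups, so it is $\Fp$-acyclic. By (C3), $c$ is a mod $p$ homology isomorphism. Lemma \ref{acyclic}(2) shows that $F'$ is $\Fp$-acyclic. This holds for every $p$, so the homotopy groups of $F'$ are uniquely divisible.
\end{proof}

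\subsection{Lifting vector bundles}

\begin{defn}\label{rdim}
A real vector bundle $\xi$ of rank $n$ over a $CW$-complex has {\sl rational dimension at most $d$} if its classifying map factors up to homotopy through a map $Z\longrightarrow BO(n)$ such that
\[
H^j(\widetilde Z;\Q)=0\quad\text{for } j>d .
\]
Here $\widetilde Z$ is the pullback of the double cover $BSO(n)\longrightarrow BO(n)$.
\end{defn}

\begin{prop}\label{lift}
A vector bundle of rank $n$ and of rational dimension at most $n+1$ is the normal bundle of a Haefliger structure.
\end{prop}
\begin{proof}
By Proposition \ref{rational}, it suffices to lift $Z\longrightarrow BO(n)$ through $\nu'$. Since $F'$ is simply connected, the successive obstructions lie in the groups
\[
H^{i+1}(Z;\pi_iF'),\qquad i\geq n+1 .
\]
The local systems $\pi_iF'$ come from $BO(n)$, so they are constant on $\widetilde Z$. They consist of $\Q$-vector spaces. By the transfer, the above groups embed in $H^{i+1}(\widetilde Z;\pi_iF')$, which vanishes for $i+1>n+1$.
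\end{proof}

\begin{lem}\label{pont}
Let $\xi$ be a vector bundle of rank $n$ over a $CW$-complex.
\begin{itemize}
\item[(1)] If its rational Pontryagin classes vanish, then its rational dimension is at most $n$.
\item[(2)] If $n=3$ and $p_1(\xi)^2=0$ rationally, then its rational dimension is at most $4$.
\end{itemize}
\end{lem}
\begin{proof}
(1) Put $m=\lfloor n/2\rfloor$, and let $Z$ be the homotopy fiber of
\[
(p_1,\dots,p_m):BO(n)\longrightarrow\prod_{i=1}^mK(\Q,4i).
\]
The classifying map of $\xi$ lifts to $Z$, and $\widetilde Z$ is the homotopy fiber of the corresponding map on $BSO(n)$. The ring $H^*(BSO(n);\Q)$ is a free module over $\Q[p_1,\dots,p_m]$. A basis is $\{1\}$ if $n$ is odd, and $\{1,e\}$ if $n$ is even, where $e$ is the Euler class. By the Eilenberg--Moore spectral sequence, $H^*(\widetilde Z;\Q)$ has the same basis over $\Q$. It therefore vanishes above degree $n$.

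(2) Let $Z$ be the homotopy fiber of $p_1^2:BO(3)\longrightarrow K(\Q,8)$. The ring $H^*(BSO(3);\Q)=\Q[p_1]$ is free over $\Q[p_1^2]$ with basis $\{1,p_1\}$. As before, $H^*(\widetilde Z;\Q)$ is concentrated in degrees $0$ and $4$.
\end{proof}

\begin{rem}\label{range}
The same proofs show that if $F$ is $c$-connected, then every bundle of rank $n$ and of rational dimension at most $c$ is the normal bundle of a Haefliger structure. The value conjectured by Haefliger and Thurston is $c=2n$ (see \cite{N3}). We use only $c=n+1$. This suffices for a complete answer in codimension three because $\Q[p_1]$ vanishes in degrees $5$ and $6$.
\end{rem}

\section{Verification for diffeomorphism groups}
In this section, $M$ is a closed manifold of dimension $n\geq1$, and $G=\Diff(M)$.

\begin{prop}\label{diff}
There is a map $W\longrightarrow BG^\delta$ whose composite with $\eta$ is $\Fp$-acyclic for every prime $p$.
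\end{prop}

Let $\pi:\mathcal M\longrightarrow BG$ be the universal $M$-bundle, and let $t:\mathcal M\longrightarrow BO(n)$ classify its vertical tangent bundle. For a fibration $q$ over $BO(n)$, let $L(q)\longrightarrow BG$ be the fibration whose fiber over $b$ is the space of lifts of $t|_{\pi^{-1}(b)}$ through $q$. Lifting a map $f:X\longrightarrow BG$ to $L(q)$ is thus the same as lifting $f^*\mathcal M\longrightarrow BO(n)$ through $q$.

The bundle $\eta^*\mathcal M$ is flat. Its horizontal foliation defines a Haefliger structure whose normal bundle is the vertical tangent bundle. Hence $\eta$ lifts to a map
\[
\mu:BG^\delta\longrightarrow L(\nu).
\]
The Mather--Thurston theorem states that $\mu$ induces an isomorphism on the integral homology of the homotopy fibers over $BG$. See \cite{T1, Ma, Mc} for the theorem, and \cite[Section 1.2.2]{N1} and \cite[Section 1.2]{Me} for its form over $BG$.

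\begin{lem}\label{fibers}
$(1)$ The map $\mu$ is acyclic.

$(2)$ The fiber of $L(\nu')\longrightarrow BG$ is $\Fp$-acyclic for every $p$, and its homotopy groups are torsion-free.
\end{lem}
\begin{proof}
Triangulate $M$. Let $q$ be $\nu$ or $\nu'$, with fiber $F_q$, and let $Y_k$ be the space of lifts through $q$ over the $k$-skeleton. Put $Y_{-1}=*$. Since $F_q$ is $n$-connected, the restriction $Y_k\longrightarrow Y_{k-1}$ is a surjective fibration for $k\leq n$. Its fibers are homotopy equivalent to finite products of copies of $\Omega^kF_q$. The fiber of $L(q)\longrightarrow BG$ is $Y_n$.

(1) For $q=\nu$, all these loop spaces are simply connected by (H1), and hence so is $Y_n$. The homotopy fibers of $\mu$ are those of $\Bb G\longrightarrow Y_n$. They are acyclic by the Mather--Thurston theorem and Lemma \ref{acyclic}(2).

(2) For $q=\nu'$, each $\Omega^kF'$ with $k\leq n$ is a connected nilpotent space whose homotopy groups are $\Q$-vector spaces. It is therefore $\Fp$-acyclic. By induction on $k$, so is $Y_k$.

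For $k<n$, both $\Omega^kF'$ and $Y_k$ are simply connected. The homotopy exact sequences now show inductively that all the homotopy groups of $Y_k$, for $k\leq n$, are abelian and uniquely divisible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diff}]
Proposition \ref{rational} gives a map $L(\nu')\longrightarrow L(\nu)$ over $BG$. Let $W$ be its homotopy pullback along $\mu$. Then $W$ maps to $BG^\delta$, and its map to $BG$ is homotopic to the composite
\[
W\longrightarrow L(\nu')\longrightarrow BG .
\]
By Lemma \ref{fibers}, the first map is acyclic and the second is $\Fp$-acyclic for every $p$.
\end{proof}

\section{Local structure of gauge groups}
In this section, we prove a local-to-global principle that replaces the Mather--Thurston theorem for gauge groups. The use of small supports to trivialize an action on homology is in the spirit of the arguments of McDuff \cite{Mc} and Segal \cite{Se} for diffeomorphism groups.

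Fix $M$, $H$, and $P$ as in Theorem \ref{main}(2), and a smooth triangulation of $M$. We regard gauge transformations as sections of the bundle of groups $\mathrm{Ad}\,P$. For a compact set $L\subset M$, define
\[
G_\bullet(L)=\colim_{U\supset L}S^{\D}\Gau(P|_U),\qquad \Bb(L)=G_\bullet(L)/G_0(L),
\]
where $U$ runs over the open neighborhoods of $L$. The group of vertices $G_0(L)$ acts on the right. Then $\Bb(M)=\Bb\Gau(P)$, and $\Bb(\emptyset)$ is a point.

We call $g\in G_q(L)$ {\sl normalized} if its value at the vertex $(0)$ is $1$. Each simplex of $\Bb(L)$ has a unique normalized representative. In particular, $\Bb(L)$ is a Kan complex with one vertex.

\begin{prop}\label{descent}
The restriction map
\[
\Bb(M)^\wedge_p\longrightarrow\holim_\sigma\ \Bb(\sigma)^\wedge_p
\]
is a weak equivalence, where $\sigma$ runs over the closed simplices of the triangulation.
\end{prop}

The proof rests on two lemmas.

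\begin{lem}\label{extension}
Let $V$ be an open neighborhood of a compact set $L'$. Every normalized $g\in G_q(L')$ is the germ of a normalized $\widetilde g\in G_q(M)$ that equals $1$ outside a compact subset of $V$.
\end{lem}
\begin{proof}
Represent $g$ by a smooth family of sections $g(a,x)$, where $a\in\Delta^q$ and $x$ lies in an open set $U$ with $L'\subset U\subset V$. After shrinking $U$, we may assume that $g((0),x)=1$ for all $x\in U$.

Choose a smooth map $h:\Delta^q\times I\longrightarrow\Delta^q$ with
\[
h(a,0)=(0),\qquad h(a,1)=a,\qquad h((0),s)=(0).
\]
Choose a smooth function $\chi:M\longrightarrow[0,1]$ with support in $U$ that equals $1$ near $L'$. Set $\widetilde g(a,x)=g(h(a,\chi(x)),x)$ for $x\in U$, and $\widetilde g(a,x)=1$ outside the support of $\chi$. These smooth formulas agree on the overlap. By cartesian closedness, they define the required element of $G_q(M)$.
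\end{proof}

\begin{lem}\label{monodromy}
For compact sets $L'\subset L$, the restriction $\Bb(L)\longrightarrow\Bb(L')$ is a Kan fibration. Its fiber $\Phi(L,L')$ is connected, and $\pi_1\Bb(L')$ acts trivially on $H_*(\Phi(L,L');\Fp)$.
\end{lem}
\begin{proof}
The restriction is equivariant for the left action of $G_\bullet(L)$. This action is transitive in each degree on $\Bb(L)$, and also on $\Bb(L')$ by Lemma \ref{extension}. An equivariant map between homogeneous spaces of a simplicial group is a Kan fibration.

The simplices of $\Phi=\Phi(L,L')$ are the cosets whose normalized representative equals $1$ near $L'$. Thus $\Phi$ has one vertex.

Represent an element of $\pi_1\Bb(L')$ by a normalized $\gamma\in G_1(L')$, and let $\widetilde\gamma\in G_1(L)$ be any normalized lift. Left multiplication by $\widetilde\gamma$ gives a map $\Delta[1]\times\Phi\longrightarrow\Bb(L)$ that covers the loop $\gamma$ and starts at the inclusion. Hence the monodromy along $\gamma$ is represented by left multiplication by the end point $g=\widetilde\gamma((1))\in G_0(L)$.

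Let $C\subset\Phi$ be a finite subcomplex. The normalized representatives of its simplices all equal $1$ on one neighborhood $V$ of $L'$. By Lemma \ref{extension}, we can choose $\widetilde\gamma$ with support in $V$. Then $g$ commutes with each such representative $f$, so
\[
gf\,G_0(L)=fg\,G_0(L)=f\,G_0(L).
\]
Thus $g$ fixes $C$ pointwise. The action on homology does not depend on the choice of lift, and every homology class is carried by a finite subcomplex. The action is therefore trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{descent}]
Write $D(L)=\Bb(L)^\wedge_p$.

{\sl Step 1: Unions of two sets.}
Let $L=L_1\cup L_2$ with $L_1$ and $L_2$ compact. We claim that the restriction
\[
\Phi(L,L_1)\longrightarrow\Phi(L_2,L_1\cap L_2)
\]
is an isomorphism. It is clearly injective.

For surjectivity, take a family defined on a neighborhood $U$ of $L_2$ that equals $1$ on an open set $V$ with $L_1\cap L_2\subset V\subset U$. Choose disjoint open neighborhoods $V_1$ of $L_1\setminus V$ and $V_2\subset U$ of $L_2\setminus V$. The given family on $V\cup V_2$ and the constant family $1$ on $V\cup V_1$ agree on the intersection $V$. Together they define the required extension.

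By Lemma \ref{monodromy} and (C5), the horizontal maps in
\[
\begin{array}{ccc}
D(L)&\longrightarrow&D(L_1)\\
\downarrow&&\downarrow\\
D(L_2)&\longrightarrow&D(L_1\cap L_2)
\end{array}
\]
have homotopy fibers $\Phi(L,L_1)^\wedge_p$ and $\Phi(L_2,L_1\cap L_2)^\wedge_p$, respectively. Since $D(L_1)$ is connected, the square is homotopy cartesian.

{\sl Step 2: Induction.}
For a subcomplex $L$, put $D'(L)=\holim_{\sigma\subset L}D(\sigma)$. The functor $D'$ also takes the square associated with a union of two subcomplexes to a homotopy cartesian square. The map $D(L)\longrightarrow D'(L)$ is a weak equivalence if $L$ is empty or a simplex. Any other subcomplex is the union of two proper subcomplexes. The result follows by induction on the number of simplices.
\end{proof}

\section{Verification for gauge groups}
In this section, we keep the notation of Section 6 and put $G=\Gau(P)$.

\begin{prop}\label{gauge}
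The group $G$ is $p$-split for every prime $p$.
\end{prop}

We begin with the first hypothesis of Lemma \ref{criterion}.

\begin{lem}\label{H1}
$H_1(\Bb G;\Fp)=0$.
\end{lem}
\begin{proof}
The group $H_1(\Bb G;\Z)$ is generated by smooth paths in $G$, taken modulo right translation. The class of a path is the sum of the classes of the pieces of any subdivision. It is unchanged by smooth homotopies with fixed end points.

The fiberwise exponential map is a diffeomorphism from a fiberwise convex neighborhood of the zero section of $\mathrm{ad}\,P$ onto a neighborhood of the unit section of $\mathrm{Ad}\,P$. Since $M$ is compact, subdivision reduces us to paths $\exp\zeta(t)$ with $\zeta(0)=0$. Such a path is homotopic to $\exp(t\zeta(1))$ with fixed end points. The class of the latter is $p$ times that of $\exp(t\zeta(1)/p)$. Thus $H_1(\Bb G;\Z)$ is $p$-divisible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauge}]
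By Lemmas \ref{criterion} and \ref{H1}, it suffices to construct a section of the fiberwise $p$-completion of $\eta$. We do this in three steps.

{\sl Step 1: Local models.}
For a closed simplex $\sigma$, let $\mathcal P(\sigma)$ be the simplicial groupoid with two objects, $P$ and the trivial bundle $\Theta=M\times H$. The morphism complex from $Q$ to $Q'$ is
\[
\colim_{U\supset\sigma}S^{\D}\mathrm{Iso}(Q|_U,Q'|_U).
\]
Let $\mathcal P_0(\sigma)$ be its groupoid of vertices. Restriction to faces makes both into strict diagrams on the poset of simplices. Put $Y(\sigma)=B\mathcal P(\sigma)$, and let $\widehat Y(\sigma)\longrightarrow Y(\sigma)$ be the fiberwise $p$-completion of $B\mathcal P_0(\sigma)\longrightarrow Y(\sigma)$.

The simplex $\sigma$ has a basis of smoothly contractible open neighborhoods $U$. On each of them, $P$ is trivial, and the inclusion of constants $H\longrightarrow C^\infty(U,H)$ is a smooth homotopy equivalence. This has two consequences, both natural in $\sigma$.
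\begin{itemize}
\item[(a)] The constant automorphisms of $\Theta$ define a map from $BH^\delta\longrightarrow BH$ to $B\mathcal P_0(\sigma)\longrightarrow Y(\sigma)$, and $BH\longrightarrow Y(\sigma)$ is a weak equivalence.
\item[(b)] The automorphisms of $P$ define weak equivalences $BG_0(\sigma)\longrightarrow B\mathcal P_0(\sigma)$ and $BG_\bullet(\sigma)\longrightarrow Y(\sigma)$. Hence the fiber of $\widehat Y(\sigma)$ over $P$ is naturally equivalent to $\Bb(\sigma)^\wedge_p$.
\end{itemize}

{\sl Step 2: A section for the local models.}
By Proposition \ref{lie} and Lemma \ref{section}, the fiberwise $p$-completion of $BH^\delta\longrightarrow BH$ has a section. Fix one. By (a) and (C1), it gives maps $BH\longrightarrow\widehat Y(\sigma)$ that are compatible with restriction and whose composites to $Y(\sigma)$ are weak equivalences. Taking homotopy limits, we see that
\[
\rho:\holim_\sigma\widehat Y(\sigma)\longrightarrow\holim_\sigma Y(\sigma)
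\]
has a right inverse up to homotopy.

{\sl Step 3: Gluing.}
Restriction of gauge transformations gives a commutative square
\[
\begin{array}{ccc}
(\widehat{BG^\delta})_p&\longrightarrow&\holim_\sigma\widehat Y(\sigma)\\
\downarrow&&\ \ \downarrow\rho\\
BG&\longrightarrow&\holim_\sigma Y(\sigma).
\end{array}
\]
By (b), the induced map on vertical homotopy fibers over the base point of $BG$ is the map of Proposition \ref{descent}. Since $BG$ is connected, the square is homotopy cartesian. The right inverse of $\rho$ therefore pulls back to a section of the left vertical fibration.
\end{proof}

\section{Proofs of the main results}
In this section, we assemble the results of Sections 4--7. The case $\dim M=0$ is covered by Proposition \ref{lie} or is trivial, so we assume that $\dim M\geq 1$.

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{homology}}

\begin{proof}[Proof of Theorem \ref{main}]
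Propositions \ref{diff} and \ref{gauge} treat $\Diff(M)$ and $\Gau(P)$. Let $G'$ be an open subgroup of one of these groups $G$. It is a union of components, so $B(G')^\delta$ is the homotopy pullback of $\eta$ along the covering $BG'\longrightarrow BG$. Pulling back $W$ along this covering shows that $G'$ is $p$-split.
\end{proof}

\begin{proof}[Proof of Corollary \ref{homology}]
(1) The system $A$ is the direct sum of its primary parts $A_p$. For $W$ as in Definition \ref{split}, the composite
\[
H_k(W;A_p)\longrightarrow H_k(BG^\delta;A_p)\longrightarrow H_k(BG;A_p)
\]
is an isomorphism by Lemma \ref{acyclic}(1). This splits the second map.

(2) The torsion subgroup of $H_k(BG;\Z)$ is the image of the Bockstein homomorphism from $H_{k+1}(BG;\Q/\Z)$. Apply Part 1 and the naturality of the Bockstein homomorphism.

(3) The first assertion follows as in Part 1. If an integral class is killed by $\eta^*$, then its reduction modulo every $m$ vanishes. It is thus divisible by every positive integer, and so it is zero when $H^k(BG;\Z)$ is finitely generated.
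\end{proof}

\subsection{Proofs of Theorems \ref{foliation} and \ref{flat}}

\begin{proof}[Proof of Theorem \ref{foliation}]
Suppose that the rational Pontryagin classes of $\xi$ vanish, or that $n=3$ and $p_1(\xi)^2=0$ rationally. By Lemma \ref{pont}, the rational dimension of $\xi$ is at most $n+1$. By Proposition \ref{lift}, $\xi$ is the normal bundle of a Haefliger structure. Now (H3) shows that $\tau$ is homotopic to the tangent field of a foliation.

Conversely, homotopic plane fields have isomorphic normal bundles. The condition in Part 2 is therefore necessary by (H2), since $8>6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Put $G=\Diff(M)$, and let $f:X\longrightarrow BG$ classify $E$. If $f$ lifts to $L(\nu)$, then $E$ is homologically flat. Indeed, let $X'$ be the homotopy pullback of the lift along $\mu$. Then $X'\longrightarrow X$ is acyclic by Lemma \ref{fibers}(1), and its composite with $f$ lifts to $BG^\delta$.

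Under the hypothesis of Part 1, or the condition in Part 2, the bundle $T^v$ over $E$ is the normal bundle of a Haefliger structure by Lemma \ref{pont} and Proposition \ref{lift}. This says precisely that $f$ lifts to $L(\nu)$.

For the converse in Part 2, let $u:X'\longrightarrow X$ be acyclic with $u^*E$ flat. The class $p_1(T^v)^2$ vanishes rationally on $u^*E$ by (H2). The map $u^*E\longrightarrow E$ is acyclic, so it induces an isomorphism on rational cohomology. Thus the class vanishes on $E$.

In Part 3, the class $[f]\in\pi_{k+1}(BG)\cong\pi_k^{\D}(G)$ has finite order. Its image under the connecting homomorphism of $L(\nu')\longrightarrow BG$ lies in a torsion-free group by Lemma \ref{fibers}(2), and hence is zero. Therefore $f$ lifts to $L(\nu')$, and so to $L(\nu)$.
\end{proof}

\appendix
\section{A diffeological group that is not split}
In this appendix, we show that Theorem \ref{main} does not extend to all diffeological groups, even connected abelian ones.

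Let $A$ be the group of finite formal sums $\sum n_i[x_i]$ with $x_i\in\R$, $n_i\in\Z$, and $\sum n_i=0$. A plot of $A$ is a parametrization that locally has the form $u\longmapsto\sum n_i[f_i(u)]$, with constant $n_i$ and smooth $f_i$. Let $\Lambda$ be the subgroup generated by $[1]-[0]$, and give $G=A/\Lambda$ the quotient diffeology.

\begin{prop}\label{counter}
For every prime $p$, the map $\eta_*:H_2(BG^\delta;\Fp)\longrightarrow H_2(BG;\Fp)\cong\Fp$ is zero. In particular, $G$ is not $p$-split.
\end{prop}
\begin{proof}
The maps $[x]\longmapsto[tx]$ contract $A$ smoothly. The smooth homomorphism $\sum n_i[x_i]\longmapsto\sum n_ix_i$ maps $\Lambda$ isomorphically onto $\Z\subset\R$, so $\Lambda$ is discrete. The map $A\longrightarrow G$ is a diffeological principal bundle. Its homotopy exact sequence \cite[8.15 and 8.21]{IZ} shows that $\pi_1^{\D}(G)\cong\Z$ and that all the other smooth homotopy groups of $G$ vanish. Hence $BG\simeq K(\Z,2)$.

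The elements $[x]-[0]$ with $x\neq0$ form a basis of $A$, so $G^\delta$ is free abelian. Thus $H_2(BG^\delta;\Fp)$ is spanned by Pontryagin products of classes of degree one. The map $\eta$ is a homomorphism of simplicial abelian groups, and $H_1(BG;\Fp)=0$. Therefore $\eta_*$ kills all these products. The last assertion follows from Lemma \ref{acyclic}(1).
\end{proof}

\end{document}
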